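\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Generic caustics and oscillatory integrals]{Generic caustics and oscillatory integrals:\\ Arnold's conjecture on the maximal singularity index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Arnold's conjecture that the largest singularity index $\beta_l$ occurring in generic $l$-parameter families of oscillatory integrals is asymptotic to $\sqrt{2l}/6$. For $l\ge2278$ we compute $\beta_l$ exactly, and we show that the corresponding decay estimate holds uniformly in the parameters. We also prove the finer conjecture $\beta_{n(n+1)/2}=n/6$ for all $n\ge60$. The main tool is an estimate which is stable under perturbations and depends only on the $3$-jet of the phase. In addition, we find the asymptotics of the maximal index in a fixed number of variables, and the sharp dispersive estimate for generic finite-range Hamiltonians on lattices of high dimension.
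\end{abstract}

\maketitle

\section{Introduction}

Oscillatory integrals with parameters describe both short waves near a caustic and the long time behaviour of dispersive equations. This article concerns
\begin{equation}\label{eq-I}
I(t,y):=\int_{\R^m}e^{itF(x,y)}\psi(x,y)\,dx,\qquad y\in\R^l,\quad t\ge0,
\end{equation}
where $F\in C^\infty(\R^m\times\R^l)$ is real, $\psi\in C_0^\infty(\R^m\times\R^l)$ and $m,l\ge1$.

A nondegenerate critical point of $f=F(\cdot,y)$ contributes a term of order $t^{-m/2}$ to \eqref{eq-I}. At an arbitrary critical point $x_0$, the \emph{singularity index} is the infimum of the numbers $\beta$ such that
\[
\int_{\R^m}e^{itf(x)}\psi(x)\,dx=O(t^{-\frac m2+\beta})
\]
for all $\psi$ supported in some neighbourhood of $x_0$. Degenerate critical points can be removed from a single function by a small perturbation, but not from a family. We say that a property holds for \emph{generic} $F$ if it holds on an open dense set in the Whitney topology, and we introduce two numbers.
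\begin{itemize}
\item $\beta_l(m)$ is the infimum of those $\beta$ such that, for generic $F$, every critical point of every $F(\cdot,y)$ has singularity index at most $\beta$.
\item $\beta^u_l(m)$ is the infimum of those $\beta$ such that, for generic $F$ and every $\psi$, we have $\sup_y|I(t,y)|=O(t^{-m/2+\beta})$.
\end{itemize}
Clearly $\beta_l(m)\le\beta_l^u(m)$. The number $\beta_l:=\sup_m\beta_l(m)$ measures the greatest intensity that a generic caustic in $l$-dimensional space can have.

These indices were introduced by V. I. Arnold \cite{A73}. The classification of critical points gives $\beta_l$ for $l\le10$. For instance, $\beta_1,\dots,\beta_6$ equal $\frac16,\frac14,\frac13,\frac38,\frac5{12},\frac12$, and $\beta_{10}=\frac23$. For general $l$, Arnold conjectured that
\begin{equation}\label{eq-A1}
\beta_l\sim\frac{\sqrt{2l}}6\qquad\text{as }l\to\infty,
\end{equation}
and that a nondegenerate cubic form has the largest index in its codimension, that is,
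\begin{equation}\label{eq-A2}
\beta_{n(n+1)/2}=\frac n6,
\end{equation}
see \cite{A73} and \cite[Chapter 6]{AGV}.

Less is known about $\beta^u_l(m)$. Uniform estimates were proved by J. J. Duistermaat \cite{D74} for simple singularities, and by Y. Colin de Verdi\`ere \cite{CdV} and V. N. Karpushkin \cite{K83} for parabolic and hyperbolic ones. Phases in two variables were treated by Karpushkin \cite{K84} and, for linear perturbations of smooth functions, by I. A. Ikromov, M. Kempe and D. M\"uller \cite{IKM}. See \cite{IT} for a recent result in three variables. In general a uniform estimate does not follow from the estimate at one critical point, since A. N. Varchenko \cite{V76} showed that the index can increase under a small perturbation.

The results just mentioned rely on normal forms or on low dimension, and neither is available when $l$ is large. Put
\[
r(l):=\max\Big\{r\in\mathbb N:\ \tfrac{r(r+1)}2\le l\Big\}=\Big\lfloor\tfrac{\sqrt{8l+1}-1}2\Big\rfloor .
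\]
In a generic family the Hessian has corank at most $r(l)$. This gives $\beta_l^u(m)\le r(l)/2$, which is asymptotically three times the conjectured value. To our knowledge, \eqref{eq-A1} has remained open, and \eqref{eq-A2} has been known only for $n\le4$.

Our starting point is the work of C. Bi, J. Cheng and B. Hua \cite{BCH} on the wave equation on $\Z^d$. They sort the critical points of the phase by corank. At the most degenerate one they split off the quadratic part, and identify a cubic form as the principal part for the weights $\frac12$ and $\frac13$. Karpushkin's stability lemmas then carry estimates from the principal part to the phase, uniformly in the velocity. We show that this procedure can be iterated for an arbitrary cubic form, so that no classification is needed. Our main results are the following.

\begin{theorem}\label{thm-main}
For all $l\ge1$ and $m\ge r(l)$,
\[
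\frac{r(l)}6\le\beta_l(m)\le\beta_l^u(m)\le\frac{\sqrt{2l}+7}6 .
\]
The last two inequalities hold for every $m$. In particular $\beta_l=\sqrt{2l}/6+O(1)$, and \eqref{eq-A1} is true.
\end{theorem}

\begin{theorem}\label{thm-exact}
Let $m\ge r(l)$.
\begin{itemize}
\item[(i)] If $l\ge2278$, then $\beta_l(m)=\beta_l^u(m)=r(l)/6$. Moreover, for generic $F$ and every $\psi$ there exists $C>0$ such that
\[
|I(t,y)|\le C(1+t)^{-\frac m2+\frac{r(l)}6},\qquad\forall\,(t,y)\in[0,\infty)\times\R^l.
\]
\item[(ii)] If $l=n(n+1)/2$ with $n\ge60$, then $\beta_l(m)=\beta^u_l(m)=n/6$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (i) needs some lower bound on $l$, since $\beta_2=\frac14>\frac{r(2)}6$. We do not prove \eqref{eq-A2} for $5\le n\le59$. Our argument uses only derivatives of order at most three, and these do not suffice when $n$ is small.
\end{remark}

The proof runs as follows. Let $W$ be the kernel of the Hessian at a critical point, and consider subspaces $K\subset V\subset W$ with $f'''(K,V,V)=0$. Give the weight $0$ to $K$, the weight $\frac13$ to $V/K$, and the weight $\frac12$ to the remaining directions. This suggests the index $(\dim V+2\dim K)/6$. By induction on the corank we prove that the largest of these numbers bounds the index, uniformly under small perturbations of the phase. We then count conditions. For large $l$, a pair with $K\ne0$ which could compete with the pair $(0,W)$ imposes more than $l$ conditions, so it does not occur generically.

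The rescaling used in the induction goes back to \cite{D74,CdV,K83}. The pairs with $V=W$ correspond to Thom--Boardman strata \cite{B67}. It is essential for us to allow $V\ne W$, because such pairs appear after rescaling.

One may also fix the number of variables and let $l$ grow. The case $m=1$ is elementary, and the case $m=2$ can be studied by Newton polygons \cite{V76,AGV}. We obtain the answer for every $m$. This result concerns the individual indices only.

\begin{theorem}\label{thm-fixed}
For all $m,l\ge1$,
\[
\frac m2-\beta_l(m)\ge\frac m{m+\big(m!\,(l+m+1)\big)^{1/m}} .
\]
For fixed $m$ and $l\to\infty$, we have $\frac m2-\beta_l(m)\sim m\,(m!\,l)^{-1/m}$.
\end{theorem}

Finally we turn to latt. Let $\mathcal T_R$ be the space of real trigonometric polynomials on $\T^d$ whose frequencies $z\in\Z^d$ satisfy $\sum_j|z_j|\le R$. Each $\omega\in\mathcal T_R$ is the symbol of a self-adjoint convolution operator $H$ on $\Z^d$, and $e^{-itH}$ has the kernel
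\[
G(x,t):=\frac1{(2\pi)^d}\int_{\T^d}e^{i(x\cdot\xi-t\omega(\xi))}\,d\xi .
\]
For the discrete Laplacian the decay rate is $|t|^{-d/3}$, see \cite{SK05}. For the discrete wave equation, \cite{BCH} obtains the rate $|t|^{-(2d+1)/6}$ at the most degenerate velocity in odd dimensions, and sharp uniform estimates in high dimensions were recently proved in \cite{YZ}. A generic Hamiltonian disperses much faster.

\begin{theorem}\label{thm-lattice}
Let $R\ge3$. For all $\omega$ in an open subset of $\mathcal T_R$ of full measure,
\[
\sup_{x\in\Z^d}|G(x,t)|\le C(1+|t|)^{-\frac d2+\frac{\sqrt{2d}+7}6}\log^d(2+|t|),
\]
and, if $d\ge2278$,
\[
\sup_{x\in\Z^d}|G(x,t)|\le C(1+|t|)^{-\frac d2+\frac{r(d)}6}.
\]
For every $d$ there is a nonempty open subset of $\mathcal T_R$ on which
\[
\sup_{x\in\Z^d}|G(x,t)|\ge c\,|t|^{-\frac d2+\frac{r(d)}6},\qquad |t|\ge1 .
\]
The constants $C,c>0$ depend on $\omega$.
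\end{theorem}

Section \ref{sec-pre} collects basic facts on oscillatory integrals. Theorems \ref{thm-main} and \ref{thm-exact} are proved in Section \ref{sec-proof}, Theorem \ref{thm-fixed} in Section \ref{sec-fixed}, and Theorem \ref{thm-lattice} in Section \ref{sec-lattice}.

\section{Preliminaries}\label{sec-pre}

\subsection{Basics on oscillatory integrals}

All phases are real and smooth, and we write
\[
J(t,f,\psi):=\int e^{itf(x)}\psi(x)\,dx .
\]
The derivatives $f'(x),f''(x),f'''(x)$ are regarded as symmetric multilinear forms. We fix $\chi\in C_0^\infty(\{|u|<2\})$ with $0\le\chi\le1$ and $\chi=1$ on $\{|u|\le1\}$. The function $\chi_1(u):=\chi(u)-\chi(2u)$ is supported in $\{\frac12\le|u|\le2\}$.

The following standard lemma will give the lower bounds.

\begin{lemma}\label{lem-lower}
Let $k\ge2$, and let $h$ be a form of degree $k$ on $\R^m$ which is sufficiently close to $h_0=x_1^k+\dots+x_m^k$. If $f=h+O(|x|^{k+1})$, then there exists $A(h)\ne0$ such that
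\[
\lim_{t\to\infty}t^{m/k}J(t,f,\psi)=A(h)\psi(0)
\]
for all $\psi$ supported near the origin.
\end{lemma}

\begin{proof}
Near the origin, $|f'(x)|\ge c|x|^{k-1}$ and $|\partial^\gamma f(x)|\le C_\gamma|x|^{k-|\gamma|}$. The functions $f_t(u)=tf(t^{-1/k}u)$ satisfy the same bounds, and they converge to $h$ as $t\to\infty$. We have
\[
t^{m/k}J(t,f,\psi)=\int e^{if_t(u)}\psi(t^{-1/k}u)\Big(\chi(u)+\sum_{j\ge1}\chi_1(2^{-j}u)\Big)du .
\]
Integration by parts shows that the $j$-th term is $O(2^{-j})$, uniformly in $t\ge1$. Hence the limit exists and equals $A(h)\psi(0)$, where
\[
A(h)=\int e^{ih(u)}\chi(u)\,du+\sum_{j\ge1}\int e^{ih(u)}\chi_1(2^{-j}u)\,du .
\]
This series converges uniformly for $h$ near $h_0$, so $A$ is continuous. Taking $f=h_0$ and a product amplitude, we find $A(h_0)=(\int_\R e^{is^k}ds)^m$. The last integral is $2\Gamma(1+\frac1k)e^{i\pi/(2k)}$ for even $k$ and $2\Gamma(1+\frac1k)\cos\frac\pi{2k}$ for odd $k$. Thus $A(h_0)\ne0$.
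\end{proof}

\subsection{Results on uniform estimates}

We use the notation of \cite{K83,BCH}, with smooth perturbations in place of holomorphic ones.

\begin{definition}
Let $\tau\le0$ and $p\in\mathbb N$. We write $M(f,x_0)\preceq(\tau,p)$ if there exist a bounded neighbourhood $U$ of $x_0$ and constants $N,\epsilon,C>0$ such that
\begin{equation}\label{eq-stable}
|J(t,f+P,\psi)|\le C(1+t)^{\tau}\log^p(2+t)\,\|\psi\|_{C^N}
\end{equation}
for all $t\ge0$, all $\psi\in C_0^\infty(U)$ and all real smooth $P$ with $\|P\|_{C^N(\R^m)}<\epsilon$.
\end{definition}

We may shrink $U$, and we may add a constant to the phase. Since $P$ can be multiplied by a cutoff, it is enough for $P$ to be defined and small on a fixed neighbourhood of $\overline U$.

\begin{lemma}\label{lem-cover}
Let $A\subset\R^m$ be compact, and let $y\mapsto f_y$ be a continuous map from a compact space $Y$ to $C^\infty(\R^m)$. Suppose that $M(f_y,x)\preceq(\tau,p)$ for all $(x,y)\in A\times Y$. Then there exist $N,\epsilon,C$ such that \eqref{eq-stable} holds for every $f=f_y$, every $\psi$ supported in $A$, and every $P$ whose $C^N$ norm on the $1$-neighbourhood of $A$ is less than $\epsilon$.
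\end{lemma}

\begin{proof}
For a fixed $y$, this follows from a finite covering of $A$ and a partition of unity. The constants so obtained, with $\epsilon$ halved, also serve for all $y'$ near $y$. We conclude by the compactness of $Y$.
\end{proof}

The next lemma is a smooth version of the reductions in \cite{K83} and \cite[Section 2]{BCH}.

\begin{lemma}\label{lem-red}
\begin{itemize}
\item[(a)] If $f'(x_0)\ne0$, then $M(f,x_0)\preceq(\tau,0)$ for every $\tau\le0$.
\item[(b)] If $f(x',x'')=f_1(x')$ and $M(f_1,0)\preceq(\tau,p)$, then $M(f,0)\preceq(\tau,p)$.
\item[(c)] Let $f'(x_0)=0$ and $W=\ker f''(x_0)$. Let $h$ be the restriction to $W$ of the cubic Taylor term of $f$ at $x_0$. If $M(h,0)\preceq(\tau,p)$ on $W$, then
\[
M(f,x_0)\preceq\Big(\tau-\frac{m-\dim W}2,\ p\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows by integration by parts, and part (b) by fixing $x''$.

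For (c), assume that $x_0=0$ and $f(0)=0$. Write $x=(x',x'')$ with $W=\{x''=0\}$. For $g$ close to $f$, the equation $\partial_{x''}g=0$ has a unique solution $x''=\zeta_g(x')$ near the origin. Put $\tilde g(x')=g(x',\zeta_g(x'))$. On a fixed neighbourhood of $0$, the map $g\mapsto\tilde g$ is continuous from $C^{N+2}$ to $C^N$. The Morse lemma with parameters and the method of stationary phase (see \cite[Section 7.7]{H90}) give, for $t\ge1$,
\[
\int e^{itg(x',x'')}\psi(x',x'')\,dx''=t^{-\frac{m-\dim W}2}e^{it\tilde g(x')}\tilde\psi_t(x'),\qquad\|\tilde\psi_t\|_{C^N}\le C\|\psi\|_{C^{N'}} .
\]
Here $N'$ depends on $N$ and $m$, the constant is uniform for $g$ near $f$ in $C^{N''}$ with $N''$ large, and $\tilde\psi_t$ is supported in the projection of the support of $\psi$.

Since $\zeta_f(x')=O(|x'|^2)$, we have $\tilde f=h+O(|x'|^4)$. Therefore $\rho^{-3}\tilde f(\rho\,\cdot)\to h$ in $C^N_{\rm loc}$ as $\rho\to0$. Fix a small $\rho$. If $g$ is close enough to $f$, then $\rho^{-3}\tilde g(\rho\,\cdot)$ is an admissible perturbation of $h$. For $\psi$ with small support, the substitution $x'=\rho u$ now gives the claim.
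\end{proof}

\section{Proof of Theorems \ref{thm-main} and \ref{thm-exact}}\label{sec-proof}

\subsection{Classification of the critical points}

\begin{definition}
Let $T$ be a symmetric trilinear form on a real vector space $W$. A \emph{null pair} of $T$ consists of subspaces $K\subset V\subset W$ with $T(K,V,V)=0$. Its \emph{type} is $(a,b)=(\dim V-\dim K,\,\dim K)$, and its \emph{weight} is $a+3b$. We denote the largest weight by $\nu(T)$. We call $T$ \emph{regular} if every null pair other than $(0,W)$ has weight less than $\dim W$.
\end{definition}

The pair $(0,W)$ is always null, so $\dim W\le\nu(T)\le3\dim W$. We apply these notions to a critical point $x_0$ of $f$ by taking $W=\ker f''(x_0)$ and $T=f'''(x_0)|_W$, and we write $\nu(f,x_0)=\nu(T)$.

Let $\mathcal J$ be the space of pairs $(Q,T)$ consisting of a symmetric bilinear form and a symmetric trilinear form on $\R^m$. Let $Z_{a,b}\subset\mathcal J$ be the set on which $T|_{\ker Q}$ has a null pair of type $(a,b)$.

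\begin{lemma}\label{lem-codim}
The set $Z_{a,b}$ is closed and semialgebraic. Its codimension is at least $q(a,b)$, where
\begin{equation}\label{eq-q}
2q(a,b):=(b+1)a^2+(b+1)^2a+\frac{b(b+1)(b+5)}3 .
\end{equation}
\end{lemma}

\begin{proof}
Put $v=a+b\le m$. The flags $K\subset V\subset\R^m$ with $\dim K=b$ and $\dim V=v$ form a compact algebraic manifold of dimension $v(m-v)+ab$. Fix such a flag. The condition $Q(V,\R^m)=0$ consists of $\binom{v+1}2+v(m-v)$ independent linear equations. The condition $T(K,V,V)=0$ says that $T|_V$ descends to $V/K$, and it consists of $\binom{v+2}3-\binom{a+2}3$ independent linear equations.

The set $Z_{a,b}$ is the projection of the resulting incidence variety. Hence it is closed and semialgebraic, of codimension at least
\[
\binom{v+1}2+\binom{v+2}3-\binom{a+2}3-ab .
\]
Expanding this expression gives $q(a,b)$.
\end{proof}

\begin{corollary}\label{cor-gen}
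For generic $F$, every null pair at every critical point of every $F(\cdot,y)$ has a type satisfying $q(a,b)\le l$.
\end{corollary}

\begin{proof}
Let $Z$ be the union of the sets $Z_{a,b}$ with $q(a,b)>l$. The conditions $F_x=0$ and $(F_{xx},F_{xxx})\in Z$ define a closed subset of the space of $3$-jets on $\R^{m+l}$. It is a finite union of submanifolds of codimension greater than $m+l$. By Thom's transversality theorem \cite[Chapter II]{GG}, the functions whose jets avoid it form an open dense set.
\end{proof}

We now compare the weight with the codimension.

\begin{lemma}\label{lem-arith}
Let $a,b\ge0$ be integers, and put $\nu=a+3b$ and $q=q(a,b)$.
\begin{itemize}
\item[(i)] We have $\nu\le\sqrt{2q}+7$.
\item[(ii)] If $b\ge1$, $\nu\ge61$ and $(a,b)\notin\{(0,21),(0,22)\}$, then $2q\ge(\nu+1)(\nu+2)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $b\le2$, then $\nu-7\le a\le\sqrt{2q}$. If $b\ge3$, then $(b+1)^2\ge2(3b-7)$ and
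\[
b(b+1)(b+5)-3(3b-7)^2=(b-1)(b-10)^2+11b-47>0 .
\]
So \eqref{eq-q} gives $2q\ge(a+3b-7)^2$.

(ii) By \eqref{eq-q},
\[
\Delta:=2q-(\nu+1)(\nu+2)=ba^2+(b^2-4b-2)a+e(b),\qquad e(b)=\frac{b(b+1)(b-22)-6}3 .
\]
If $b\ge23$, then all three terms are nonnegative. If $20\le b\le22$, then $a\ge1$ and $e(b)\ge-282$, so $\Delta\ge20+318-282>0$. If $1\le b\le19$, then $e(b)>-47b$, and hence
\[
\frac\Delta b>a^2+\Big(b-4-\frac2b\Big)a-47 .
\]
For $b\in\{18,19\}$ we have $a\ge4$, and the right side is at least $16+52-47>0$. For $b\le17$ we have $a\ge10$, and the right side is at least $a^2-5a-47>0$.
\end{proof}

\subsection{Reductions}\label{ssec-red}

The upper bounds rest on the following estimate, which is proved in Section \ref{ssec-cubic}.

\begin{prop}\label{prop-key}
Let $x_0$ be a critical point of a smooth function $f$ on $\R^m$. Then
\[
M(f,x_0)\preceq\Big(-\frac m2+\frac{\nu(f,x_0)}6,\ m\Big).
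\]
If the critical point is regular, the second entry can be replaced by $0$.
\end{prop}

Let $F$ be as in Corollary \ref{cor-gen}, and put
\[
\nu_l:=\max\{a+3b:\ q(a,b)\le l\}.
\]
Then $\nu(F(\cdot,y),x)\le\nu_l$ at every critical point. Proposition \ref{prop-key}, Lemma \ref{lem-red}(a) and Lemma \ref{lem-cover} give
\begin{equation}\label{eq-upper}
\sup_y|I(t,y)|\le C(1+t)^{-\frac m2+\frac{\nu_l}6}\log^m(2+t).
\end{equation}
Thus $\beta^u_l(m)\le\nu_l/6$. By Lemma \ref{lem-arith}(i) we have $\nu_l\le\sqrt{2l}+7$, which is the upper bound in Theorem \ref{thm-main}.

Next let $l=n(n+1)/2$ with $n\ge60$. We claim that $\nu_l\le n$. Suppose that $\nu=a+3b\ge n+1$. It suffices to show that $q(a,b)>\nu(\nu-1)/2$, because $\nu(\nu-1)/2\ge l$. If $b=0$, then $q(a,0)=\nu(\nu+1)/2$. If $b\ge1$, we use Lemma \ref{lem-arith}(ii) and check the two exceptional types directly:
\[
q(0,21)=2002>\frac{63\cdot62}2,\qquad q(0,22)=2277>\frac{66\cdot65}2 .
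\]
This proves the upper bound in Theorem \ref{thm-exact}(ii).

Finally let $l\ge2278$, so that $r=r(l)\ge67$. A type with $b\ge1$ and $a+3b\ge r$ is not exceptional, and Lemma \ref{lem-arith}(ii) gives $q(a,b)\ge(r+1)(r+2)/2>l$. A type with $b=0$ and $a>r$ also has $q(a,b)>l$. Hence every null pair at a critical point of $F(\cdot,y)$ has weight less than $r$, unless it has type $(r,0)$.

In particular the corank is at most $r$. If it is less than $r$, then $\nu\le r-1$. If it equals $r$, then the critical point is regular and $\nu=r$. In both cases Proposition \ref{prop-key} yields
\[
M(F(\cdot,y),x)\preceq\Big(-\frac m2+\frac r6,\ 0\Big).
\]
Lemma \ref{lem-red}(a) and Lemma \ref{lem-cover} now give the estimate in Theorem \ref{thm-exact}(i).

\subsection{The most degenerate case}

We prove the lower bound $\beta_l(m)\ge r/6$, where $r=r(l)\le m$. Label $r(r+1)/2$ of the parameters as $y_{ij}$, $1\le i\le j\le r$, and keep the other parameters equal to zero. Let
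\[
F_0(x,y)=\sum_{i\le r}\big(x_i^3+y_{ii}x_i\big)+\sum_{i<j\le r}y_{ij}x_ix_j+\sum_{i>r}x_i^2 .
\]
Write $x=(x',x'')\in\R^r\times\R^{m-r}$. For $F$ near $F_0$, consider the Schur complement
\begin{equation}\label{eq-schur}
\Sigma_F:=F_{x'x'}-F_{x'x''}\,(F_{x''x''})^{-1}F_{x''x'} .
\end{equation}
It vanishes exactly where $F_{xx}$ has corank $r$.

For $F=F_0$, the map $(x,y)\mapsto(F_x,\Sigma_F)$ vanishes at the origin. Its linear part has the components
\[
y_{ii}\ \ (i\le r),\qquad 2x_i\ \ (i>r),\qquad 6x_i\ \ (i\le r),\qquad y_{ij}\ \ (i<j\le r),
\]
so it is invertible. Consequently, for every $F$ which is $C^3$-close to $F_0$ near the origin, some $f=F(\cdot,y)$ has a critical point of corank $r$. In suitable linear coordinates on the kernel of the Hessian, the cubic term $h$ is close to $\sum_{i\le r}x_i^3$.

By the splitting lemma, $f$ is smoothly equivalent, up to a constant, to the sum of a nondegenerate quadratic form in $x''$ and a function $h(x')+O(|x'|^4)$. Take a product amplitude in these coordinates. By Lemma \ref{lem-lower}, the integral has the exact order $t^{-(m-r)/2-r/3}$. Thus the singularity index is at least $r/6$ for all $F$ in a nonempty open set, and $\beta_l(m)\ge r/6$.

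Theorems \ref{thm-main} and \ref{thm-exact} will therefore follow once Proposition \ref{prop-key} is proved.

\subsection{Proof of Proposition \ref{prop-key}}\label{ssec-cubic}

Let $T$ be a symmetric trilinear form on a Euclidean space $W$ of dimension $w$, and let $h(x)=T(x,x,x)/6$. Then $h''(x)=T(x,\cdot,\cdot)$. By Lemma \ref{lem-red}(c), it suffices to show that
\begin{equation}\label{eq-claim}
M(h,0)\preceq\Big(-\frac w2+\frac{\nu(T)}6,\ w\Big),
\end{equation}
and that $M(h,0)\preceq(-\frac w3,0)$ when $T$ is regular. We use induction on $w$, the case $w=0$ being trivial. Put
\[
K_0:=\{e\in W:\ T(e,\cdot,\cdot)=0\}.
\]

\subsubsection{The case $K_0\ne0$}
Here $(K_0,W)$ is a null pair, so $T$ is not regular. Write $W=W'\oplus K_0$ and $T'=T|_{W'}$. If $(K,V)$ is a null pair of $T'$, then $(K\oplus K_0,V\oplus K_0)$ is a null pair of $T$. Hence $\nu(T)\ge\nu(T')+3\dim K_0$, which means that
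\[
-\frac{\dim W'}2+\frac{\nu(T')}6\le-\frac w2+\frac{\nu(T)}6 .
\]
Since $h$ does not depend on the variables in $K_0$, \eqref{eq-claim} follows from the induction hypothesis and Lemma \ref{lem-red}(b).

\subsubsection{The case $K_0=0$}
Put
\[
\nu':=\max_{V\subsetneq W}\nu(T|_V),\qquad\tau':=-\frac w2+\frac{\nu'}6<0 .
\]
Then $\nu'\le\nu(T)$, and $\nu'<w$ if $T$ is regular.

\medskip
\textbf{Step 1.} We first treat the perturbations of $h$ by terms of lower degree. The map $e\mapsto T(e,\cdot,\cdot)$ is an isomorphism of $W$ onto a space $E$ of symmetric bilinear forms. For a linear form $L$ and a symmetric bilinear form $Q$ orthogonal to $E$, let
\[
p_{L,Q}(u):=L(u)+\tfrac12Q(u,u)+h(u).
\]
We claim that
\begin{equation}\label{eq-lowerdef}
M(p_{L,Q},u)\preceq(\tau',w-1)\qquad\text{whenever }(L,Q,u)\ne(0,0,0).
\end{equation}

The Hessian of $p_{L,Q}$ at $u$ is $Q+T(u,\cdot,\cdot)$. By orthogonality, it vanishes only if $Q=0$ and $u=0$, and then the gradient is $L\ne0$. So either $u$ is not a critical point, or the kernel $V$ of the Hessian is a proper subspace of $W$. In the first case we use Lemma \ref{lem-red}(a). In the second case, the cubic Taylor term at $u$ is $h$. The induction hypothesis for $T|_V$ and Lemma \ref{lem-red}(c) then give the exponent
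\[
-\frac{w-\dim V}2-\frac{\dim V}2+\frac{\nu(T|_V)}6\le\tau',
\]
with at most $w-1$ logarithms. This proves \eqref{eq-lowerdef}.

We apply Lemma \ref{lem-cover} to the phases $p_{L,Q}$ on each of the two compact sets
\begin{equation}\label{eq-compact}
\big\{\max(|L|,|Q|)\le1,\ \tfrac12\le|u|\le2\big\},\qquad
\big\{\max(|L|,|Q|)=1,\ |u|\le2\big\}.
\end{equation}
Let $N\ge3$ and $\epsilon_0>0$ be constants which serve for both sets. They depend only on $T$.

\medskip
\textbf{Step 2.} Let $g=h+P$ with $\|P\|_{C^N(W)}<\epsilon$, where $\epsilon$ is small. Let $\psi$ be supported in $\{|x|<\frac14\}$, and let $t\ge1$. Denote by $\pi$ the orthogonal projection onto $E$. The equation
\[
\pi g''(x)=T(x,\cdot,\cdot)+\pi P''(x)=0
\]
has a solution $x_*=O(\epsilon)$, by the contraction principle. Put
\[
L=g'(x_*),\qquad Q=g''(x_*),\qquad\rho=\max\big(|L|^{1/2},\,|Q|,\,t^{-1/3}\big).
\]
Then $Q$ is orthogonal to $E$. For small $\epsilon$ we have $|x_*|\le\frac14$ and $\rho\le1$.

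For $\rho\le R\le1$, define $g_R(u)=R^{-3}\big(g(x_*+Ru)-g(x_*)\big)$. Since $h$ is a cubic form,
\[
g_R(u)-p_{L/R^2,\,Q/R}(u)=R^{-3}\Big(P(x_*+Ru)-\sum_{j\le2}\frac{R^j}{j!}P^{(j)}(x_*)(u,\dots,u)\Big).
\]
By Taylor's formula, the right side has $C^N$ norm $O(\epsilon)$ on $\{|u|\le3\}$, uniformly in $R$. We choose $\epsilon$ so that this norm is less than $\epsilon_0$. Note also that $|L|/R^2\le1$ and $|Q|/R\le1$.

\medskip
\textbf{Step 3.} Decompose $\psi$ by means of
\[
1=\chi\Big(\frac{x-x_*}\rho\Big)+\sum_{R=2^j\rho,\ j\ge1}\chi_1\Big(\frac{x-x_*}R\Big).
\]
Only terms with $R\le1$ contribute. We assign the scale $R=\rho$ to the first term. After the substitution $x=x_*+Ru$, the term of scale $R$ has modulus $R^w|J(tR^3,g_R,\psi_R)|$, where $\|\psi_R\|_{C^N}\le C\|\psi\|_{C^N}$. We claim that
\begin{equation}\label{eq-piece}
|J(tR^3,g_R,\psi_R)|\le C(tR^3)^{\tau'}\log^{w-1}(2+tR^3)\,\|\psi\|_{C^N}.
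\end{equation}
For $R>\rho$, this follows from Step 2 and the estimate on the first set in \eqref{eq-compact}. For $R=\rho>t^{-1/3}$ we have $\max(|L|/R^2,|Q|/R)=1$, and we use the second set. For $R=\rho=t^{-1/3}$ the estimate is trivial.

The numbers $s=tR^3$ lie in $[1,t]$ and form a geometric progression with ratio $8$. Summing \eqref{eq-piece} over them, and using $\frac w3+\tau'=\frac{\nu'-w}6$, we obtain
\[
|J(t,g,\psi)|\le C\,t^{-\frac w3}\sum_s s^{\frac{\nu'-w}6}\log^{w-1}(2+s)\,\|\psi\|_{C^N}.
\]
If $\nu'<w$, the sum is bounded and $M(h,0)\preceq(-\frac w3,0)$. This covers regular $T$, and it implies \eqref{eq-claim} because $\nu(T)\ge w$. If $\nu'\ge w$, the sum is at most $Ct^{(\nu'-w)/6}\log^w(2+t)$. Then $M(h,0)\preceq(\tau',w)$, which implies \eqref{eq-claim} because $\nu'\le\nu(T)$. This completes the induction. \qed

\begin{remark}
Proposition \ref{prop-key} need not be sharp for an individual phase. For $x_1x_2x_3$ it gives the exponent $-\frac12$, whereas the true exponent is $-1$, see \cite{K83,BCH}. It is sharp for a generic cubic form in many variables, because such a form has no large null pair with $K\ne0$.
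\end{remark}

\section{A fixed number of variables}\label{sec-fixed}

\subsection{Basic concepts and results}

Let $\mathfrak a$ be a nonzero ideal on a smooth complex variety $X$, vanishing at a point $p$. Its \emph{log canonical threshold} is
\[
\lct_p\mathfrak a=\min_E\frac{A(E)}{\ord_E\mathfrak a}.
\]
Here $E$ runs over the prime divisors on smooth birational models of $X$ whose centre contains $p$, and $A(E)-1$ is the order along $E$ of the Jacobian of the birational morphism. The zero ideal has threshold $0$. We use the following published results.

\begin{itemize}
\item[\textbf{(1)}] Restriction to a smooth subvariety through $p$ does not increase $\lct_p$, see \cite[Section 9.5]{L04}.
\item[\textbf{(2)}] Let $S$ be a smooth irreducible variety, and let $\Phi$ be a regular function on $\C^m\times S$ which vanishes on $\{0\}\times S$. Then $s\mapsto\lct_0\Phi(\cdot,s)$ is lower semicontinuous in the Zariski topology, and it equals $\lct_{(0,s)}\Phi$ for general $s$, see \cite[Section 9.5]{L04}.
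\item[\textbf{(3)}] If $\mathfrak a$ is a proper ideal of finite colength in the local ring $\mathcal O$ of $\C^m$ at $0$, then $\dim\mathcal O/\mathfrak a\ge m^m/\big(m!\,(\lct_0\mathfrak a)^m\big)$, see \cite{dFEM}.
\item[\textbf{(4)}] If a nonzero real polynomial $f$ satisfies $f(0)=0$ and $f'(0)=0$, then its singularity index at $0$ is at most $\frac m2-\lct_0f$, see \cite{V76} and \cite[Chapter 7]{AGV}.
\item[\textbf{(5)}] Given $l$, for all large $D$ there is an algebraic set of codimension greater than $l$ in the space of $D$-jets of critical germs with the following property. Every smooth germ whose jet lies outside this set is smoothly equivalent to its Taylor polynomial of degree $D$, see \cite{T68}.
\end{itemize}

\subsection{Proof of Theorem \ref{thm-fixed}}

Fix $\alpha$ with
\begin{equation}\label{eq-alpha}
0<\alpha<\frac m{m+\big(m!\,(l+m+1)\big)^{1/m}},
\end{equation}
and take $D\ge l+m+1$ so large that \textbf{(5)} applies. Let $\mathcal V$ be the space of complex polynomials of degree at most $D$ without constant or linear terms. By \textbf{(2)}, the set
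\[
Z=\{f\in\mathcal V:\ \lct_0f\le\alpha\}
\]
is Zariski closed. We shall bound its codimension through its tangent spaces, an idea used by Varchenko \cite{V82} for the strata $\mu=\mathrm{const}$.

\medskip
\textbf{Step 1.} We show that $Z$ has codimension greater than $l$. Suppose instead that some irreducible component has codimension at most $l$, and let $S$ be its smooth locus. Put $\Phi(x,f)=f(x)$ on $\C^m\times S$, and take a general point $f\in S$. By \textbf{(2)}, there is a divisor $E$ whose centre contains $(0,f)$ and which satisfies $A(E)\le\alpha\ord_E\Phi$.

Let $\partial$ be a regular vector field near $(0,f)$. By Cramer's rule, its coefficients in local coordinates at a general point of $E$ have poles of order at most $A(E)-1$ along $E$. Therefore
\[
\ord_E\partial\Phi\ge\ord_E\Phi-A(E)\ge\frac{1-\alpha}\alpha A(E).
\]
So the ideal generated by the derivatives of $\Phi$ along $S$ has threshold at most $\alpha/(1-\alpha)$ at $(0,f)$. Its restriction to $\C^m\times\{f\}$ is the ideal $\mathfrak a\subset\mathcal O$ generated by the tangent space $T_fS\subset\mathcal V$. By \textbf{(1)},
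\[
\lct_0\mathfrak a\le\frac\alpha{1-\alpha}.
\]

Let $\mathfrak m$ be the maximal ideal of $\mathcal O$. Since $T_fS$ has codimension at most $l$ in $\mathcal V$, the ideal $\mathfrak a+\mathfrak m^{D+1}$ has colength at most $l+m+1\le D$. Hence $\mathfrak a+\mathfrak m^j=\mathfrak a+\mathfrak m^{j+1}$ for some $j\le D$, and Nakayama's lemma gives $\mathfrak m^j\subset\mathfrak a$. Thus $\mathfrak a$ itself has colength at most $l+m+1$. Now \textbf{(3)} yields
\[
m!\,(l+m+1)\ge\Big(\frac{m(1-\alpha)}\alpha\Big)^m,
\]
which contradicts \eqref{eq-alpha}.

\medskip
\textbf{Step 2.} The real points of $Z$ form a real algebraic set of codimension greater than $l$. As in Corollary \ref{cor-gen}, for generic $F$ the $D$-jets at all critical points avoid both this set and the set in \textbf{(5)}. By \textbf{(4)}, their singularity indices are at most $\frac m2-\alpha$. Since $\alpha$ is arbitrary in \eqref{eq-alpha}, the first assertion follows.

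\medskip
\textbf{Step 3.} Let $k$ be the largest integer with $\binom{k+m-1}m-1\le l$. Then $k\sim(m!\,l)^{1/m}$ as $l\to\infty$, and we may assume that $k\ge2$. The family
\[
F_0(x,y)=\sum_{j=1}^mx_j^k+\sum_{1\le|\gamma|<k}y_\gamma x^\gamma
\]
uses at most $l$ parameters. If $F$ is close to $F_0$, the inverse function theorem gives a small $y$ for which all derivatives of $F(\cdot,y)$ of orders $1,\dots,k-1$ vanish at $x=0$. By Lemma \ref{lem-lower}, this critical point has singularity index $\frac m2-\frac mk$. Hence $\frac m2-\beta_l(m)\le m/k$. Together with the first assertion, this gives the asymptotic formula. \qed

\section{Dispersive estimates on lattices}\label{sec-lattice}

In this section we prove Theorem \ref{thm-lattice}. By conjugation we may assume that $t>0$.

\subsection{Upper bounds}

Fix $\xi^0\in\T^d$. The functions $\sin(\xi_j-\xi^0_j)$ are local coordinates at $\xi^0$, and all polynomials of degree at most $3$ in them belong to $\mathcal T_3$. Thus every $3$-jet at $\xi^0$ is attained in $\mathcal T_R$, and the map
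\[
\mathcal T_R\times\T^d\to\mathcal J,\qquad(\omega,\xi)\mapsto\big(\omega''(\xi),\omega'''(\xi)\big),
\]
is a submersion.

Consider the preimage of the union of the sets $Z_{a,b}$ with $q(a,b)>d$. By Lemma \ref{lem-codim}, it is closed, and it is a finite union of submanifolds of dimension less than $\dim\mathcal T_R$. Since $\T^d$ is compact, its projection to $\mathcal T_R$ is a closed set of measure zero. For $\omega$ outside this set, the family
\[
F(\xi,v)=v\cdot\xi-\omega(\xi)
\]
satisfies the conclusion of Corollary \ref{cor-gen} with $m=l=d$.

Choose $\eta\in C_0^\infty(\R^d)$ whose translates by $2\pi\Z^d$ sum to $1$. For $x\in\Z^d$,
\[
G(x,t)=(2\pi)^{-d}J\big(t,F(\cdot,x/t),\eta\big).
\]
If $|x/t|\ge\|\omega'\|_\infty+1$, integration by parts gives rapid decay, uniformly in $x$. The remaining velocities form a bounded set. For them, the argument of Section \ref{ssec-red} gives both upper bounds in Theorem \ref{thm-lattice}.

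\subsection{Sharpness}

Let $r=r(d)$. Since $r(r+1)/2\le d$, we can choose distinct indices $k(i,j)\in\{r+1,\dots,d\}$ for $1\le i<j\le r$. Take $\omega_0\in\mathcal T_3$ whose $3$-jet at the origin is
\[
\sum_{i\le r}\xi_i^3+\sum_{i<j\le r}\xi_{k(i,j)}\,\xi_i\xi_j+\sum_{i>r}\xi_i^2 .
\]
The Schur complement \eqref{eq-schur} of $\omega_0''$ vanishes at the origin. Its linear part has the entries $6\xi_i$ and $\xi_{k(i,j)}$, so it is a submersion there. Hence every $\omega$ near $\omega_0$ has a point $\xi^0$ at which $\omega''$ has corank $r$.

Write $\xi-\xi^0=\xi'+\xi''$, with $\xi'$ in the kernel of $\omega''(\xi^0)$ and $\xi''$ orthogonal to it. Decompose $z\in\Z^d$ in the same way. For $t\ge1$ and a small fixed $\delta>0$, let
\[
b_t(\xi)=\chi(\delta^{-1}t^{1/3}\xi')\,\chi(\delta^{-1}t^{1/2}\xi''),\qquad\sigma=\frac r3+\frac{d-r}2=\frac d2-\frac r6 .
\]
Choose $x\in\Z^d$ with $|x-t\nabla\omega(\xi^0)|\le\sqrt d$. Taylor's formula gives
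\[
|\omega(\xi)-\omega(\xi^0)-\nabla\omega(\xi^0)\cdot(\xi-\xi^0)|\le C\big(|\xi''|^2+|\xi-\xi^0|^3\big).
\]
So, if $\delta$ is small, the phase $x\cdot\xi-t\omega(\xi)$ varies by less than $1$ on the support of $b_t$. It follows that
\[
c\,t^{-\sigma}\le\Big|\int_{\T^d}e^{i(x\cdot\xi-t\omega(\xi))}b_t(\xi)\,d\xi\Big|\le(2\pi)^d\sup_{z\in\Z^d}|G(z,t)|\sum_{z\in\Z^d}|\hat b_t(z)|,
\]
where $\hat b_t(z)$ are the Fourier coefficients of $b_t$. They satisfy
\[
|\hat b_t(z)|\le Ct^{-\sigma}\big(1+t^{-1/3}|z'|+t^{-1/2}|z''|\big)^{-d-1}.
\]
The right side varies by a bounded factor on each unit cube, and its integral over $\R^d$ does not depend on $t$. Thus $\sum_z|\hat b_t(z)|\le C$, and $\sup_z|G(z,t)|\ge ct^{-\sigma}$. The proof of Theorem \ref{thm-lattice} is complete. \qed

\end{document}
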